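\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\gn}{\mathcal{G}_n}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ol}{\overline}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
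\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title[Lifts of prescribed types]{Automorphic lifts of prescribed types without the Taylor--Wiles hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rhobar$ be an $n$-dimensional conjugate self-dual automorphic mod $l$ Galois representation of a CM field $F$, with $l\nmid n$. Assuming only that $\rhobar$ is irreducible and not isomorphic to its cyclotomic twist, we show that it has automorphic lifts of all locally possible types away from $l$, with no auxiliary ramification. In particular $\rhobar$ may become reducible over $F(\zeta_l)$. The weight and the level at $l$ are arbitrary, and in the potentially diagonalizable case they can be prescribed as well. The hypothesis on the cyclotomic twist cannot be dropped.
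\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{}
Let $F$ be an imaginary CM field and $\pi$ a regular algebraic, conjugate self-dual, cuspidal (RACSDC) automorphic representation of $\GL_n(\A_F)$, with residual representation
$$\rhobar:G_F\to\GL_n(\ol{\mathbb F}_l).$$
Which local types occur among the automorphic representations congruent to $\pi$? A type can only occur at a place if the restriction of $\rhobar$ to that place has a lift of that type. The problem is to decide when these local conditions suffice.

Using the method of Khare and Wintenberger \cite{KW}, Gee \cite[Theorem 5.1.5]{Gee} showed that they suffice at split places not dividing $l$. He assumed that $l>n$ is unramified in $F$, that $\pi$ is in the Fontaine--Laffaille range, that $\rhobar(G_{F(\zeta_l)})$ is big, and that $\zeta_l$ is not in the field cut out by $\ad\rhobar$. Thorne \cite{Tho12} weakened bigness to adequacy. In \cite[Theorem 4.4.1]{BLGGT} the Fontaine--Laffaille condition became potential diagonalizability, and \cite{BG} dealt with non-split places. For Galois lifts not required to be automorphic there are further results in \cite{CEG} and, for $n=2$, in \cite{EGPZ}; the method of \cite{FKP} applies to other groups but adds ramification. All of these assume the Taylor--Wiles hypothesis that $\rhobar|_{G_{F(\zeta_l)}}$ is irreducible. The introduction to \cite{EGPZ} remarks that ideally one would assume only the cohomological vanishing which gives the expected lower bound for the dimension of the deformation ring.

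We prove such a statement in every dimension $n$ prime to $l$. Our only hypotheses are that \emph{$\rhobar$ is irreducible and $\rhobar\not\cong\rhobar\otimes\ol\epsilon$}, where $\epsilon$ is the cyclotomic character. Theorem \ref{main} then says that any choice of components of the local deformation rings away from $l$ is realised by an automorphic lift, lying on the same components as $\pi$ above $l$. Nothing is assumed about the weight of $\pi$ or about ramification at $l$. At places above $l$ where $\pi$ is potentially diagonalizable, one may also move to any other potentially diagonalizable component. Corollary \ref{real} is the analogue for symplectic representations over totally real fields, and so for Hilbert modular forms. The theorem is false without the condition on the twist (Remark \ref{sharp}). We do not treat $l\mid n$, nor changes of component at $l$ beyond the potentially diagonalizable case.

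The difficulty is that $\rhobar$ may be induced from a subfield of $F(\zeta_l)$. Induced deformations can then fill out entire components of the patched deformation space, however the Taylor--Wiles primes are chosen, and automorphy has to be carried both away from these components and back to them.

Section \ref{local} contains the local results that we need. In section \ref{global} we show that, with enough Taylor--Wiles primes, the patched space is generically reduced of the expected dimension, and that it is irreducible once a Steinberg condition is imposed at two places. The use of characteristic $l$ points, Steinberg places and connectedness comes from \cite{SW}, \cite{Tho15}, \cite{ANT} and \cite{Pan}, and the use of ultraproducts from \cite{Sch} and \cite{Swe}. Other ways around a failure of the Taylor--Wiles conditions, for $n=2$, are given in \cite{Tho16} and \cite{KT}.

In section \ref{unitary} we add and remove the Steinberg conditions. We compute the discriminant of the natural pairing on the patched module where several components cross. Self-duality and multiplicity one were used to constrain patched modules by Manning \cite{Man}; for $n=2$, Dotto and Thorne \cite{DT} remove auxiliary ramification in the residually reducible case by Mazur's principle instead. We also use Taylor's method \cite{Tay} and a theorem of Shotton \cite{Sho}. Section \ref{lifts} deduces the main theorem by base change and Harris's tensor product trick, as in \cite{BLGGT}.

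\subsection{Notation}
The prime $l$ is odd (this follows from $\rhobar\not\cong\rhobar\otimes\ol\epsilon$), and we fix $\ol\Q_l\cong\mathbb C$. Let $E/\Q_l$ be a sufficiently large finite extension, with integers $\cO$, uniformiser $\varpi$ and residue field $k$. The special fibre of an $\cO$-scheme $X$ is $\ol X$. Products of spectra of complete local rings, and their modules of differentials, are completed. Frobenius elements are geometric, and $\eta,\eta'$ denote variables of square zero.

Let $F^+$ be the maximal totally real subfield of $F$, and let $\gn$ be the group of \cite{CHT}. Homomorphisms $r:G_{F^+}\to\gn(A)$ have multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$, and $\rho$ denotes the corresponding $n$-dimensional representation of $G_F$. Write $G_v$ for a decomposition group at a place $v$ of $F^+$, and $q_v$ for the norm of $v$. If $v$ splits in $F$ we identify $r|_{G_v}$ with $\rho|_{G_v}$. Call a local representation \emph{non-degenerate} if its Weil--Deligne representation has no nonzero map to its cyclotomic twist. The representation $r_\pi$ attached to an RACSDC $\pi$ is odd, is de Rham with regular weights, and satisfies local-global compatibility at every finite place (\cite[Theorem 2.1.1]{BLGGT}, \cite{Car1}, \cite{Car2}). In particular it is everywhere non-degenerate.

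\section{Local deformation rings}\label{local}
\subsection{}
Let $K/\Q_p$ be finite with residue field of order $q$. Put $\kappa=[K:\Q_l]$ if $p=l$, and $\kappa=0$ otherwise. Let $X^\square$ be the spectrum of the universal lifting ring of some $\rhobar:G_K\to\GL_n(k)$. By a \emph{component} we mean an irreducible component of $X^\square$ if $p\ne l$, and an irreducible component of one of the potentially semi-stable loci of \cite{Kis}, with regular weights, if $p=l$. We take $E$ large enough that those we use are geometrically irreducible.

A component is $\cO$-flat of dimension $1+n^2+\kappa n(n-1)/2$, and is stable under conjugations and unramified twists which are trivial modulo the maximal ideal. Its non-degenerate points are dense. Such a point is regular and lies on only one component. Its tangent space is $Z^1(G_K,\ad\rho)$ if $p\ne l$, and the preimage there of $H^1_f$ if $p=l$. If $p\ne l$, all non-degenerate points of a component have the same restriction to inertia. For these facts see \cite[Theorem 2.1.6]{Gee}, \cite[\S1]{BLGGT}, \cite[\S\S2--3]{Sho} and \cite[\S1]{All}.

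We call the place \emph{trivial} if $p\ne l$, $\rhobar$ is trivial and $q\equiv1\pmod{l^n}$. In this case fix distinct characters $\chi_1,\dots,\chi_n$ of $\cO_K^\times$ of $l$-power order. Let $C_*$ be the locus of unramified liftings on which Frobenius has characteristic polynomial $\prod_{j=0}^{n-1}(T-q^j)$. Its special fibre is the completed unipotent cone, so $C_*$ is integral and flat of dimension $1+n^2-n$. Its generic fibre is regular, and the tangent vectors there are the coboundaries. For a partition $\lambda$ of $n$ put $n_\lambda=n!/\prod\lambda_i!$.

\begin{lemma}\label{unip}
Suppose that the place is trivial.
\begin{enumerate}
\item At a closed point of $C_*[1/l]$, with residue field $E'$, the locus of unipotently ramified liftings has completed local ring
$$E'[[t_1,b_1,\dots,t_{n-1},b_{n-1},z_1,z_2,\dots]]/(t_1b_1,\dots,t_{n-1}b_{n-1}).$$
Here $t_j=X_{j+1}-qX_j$, where $X_j$ is the Frobenius eigenvalue deforming $q^{j-1}$, and the $b_j$ are the entries of the monodromy operator. The locus $C_*$ is cut out by the $t_j$, the $b_j$ and $z_1=X_1-1$.
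\item For each partition $\lambda$ there is exactly one unipotently ramified component $C_\lambda$ with generic monodromy of type $\lambda$. It contains $C_*$. The $\ol C_\lambda$ are geometrically irreducible and have distinct generic points.
\item There is exactly one component $C_\chi$ of inertial type $\oplus\chi_i$, and as cycles $[\ol C_\chi]=\sum_\lambda n_\lambda[\ol C_\lambda]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), diagonalise Frobenius in the equation $\Phi N\Phi^{-1}=q^{-1}N$.

By \cite[Proposition 3.1]{Tay} and \cite[\S3]{Tho12}, the locus of type $\oplus\chi_i$ is irreducible, the unipotent locus is a union of components, and each irreducible component of its special fibre lies in exactly one of them. Since unipotent matrices in characteristic $l$ satisfy $\Sigma^q=\Sigma$, this special fibre is topologically the completion at the vertex of the cone of commuting pairs $(X,N)$ with $N$ nilpotent. That cone has one geometrically irreducible component for each Jordan type of $N$, and an irreducible cone stays irreducible on completion. So there are at most as many components as partitions. By (1) every partition occurs on a component through $C_*$, which proves (2).

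The main theorem of \cite{Sho} attaches to a representation $\theta$ of $\GL_n(\cO_K)$ the sum of all components, each weighted by the multiplicity of $\theta^\vee$ in a generic representation of $\GL_n(K)$ of its type. It says that for $l>2$ the reduction of this cycle depends only on the semisimplified reduction of $\theta$. Apply it to the inductions of $1$ and $\otimes\chi_i^{-1}$ from the Iwahori subgroup to get (3).
\end{proof}

We call $C_{(n)}$ the \emph{Steinberg} component. Now let the place be arbitrary, and suppose given a decomposition $\rhobar=\oplus\rhobar_j$, with stabiliser $L\subset\GL_n$. Put $u_L=(n^2-\dim L)/2$. Let $X^\square_L$ classify liftings together with a stable decomposition lifting the given one. It is formally smooth of relative dimension $2u_L$ over the product of the lifting spaces of the $\rhobar_j$. For $P\subset X^\square$ let $P_L$ be its preimage in $X_L^\square$.

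\begin{lemma}\label{levi}
If $P$ is a component or $C_*$, then $\dim\ol P_L\le\dim\ol P-\kappa u_L$. The inequality is strict if $P$ is Steinberg and $L\ne\GL_n$.
\end{lemma}
\begin{proof}
If $p\ne l$ then $\dim\ol X{}^\square_L=n^2$, which gives the bound for components. On $\ol C_{(n)}$ Frobenius has a single eigenvalue. This condition is destroyed by an unramified twist of one block, so it holds on no irreducible component of $\ol X{}^\square_L$ if $L\ne\GL_n$. For $C_*$, the unipotent cone of $L$ has dimension $\dim L-n$.

For $p=l$ we use the stacks $\mathcal X_m$ of rank $m$ \'etale $(\varphi,\Gamma)$-modules. By \cite[Theorems 1.2.1 and 4.8.12, Propositions 3.6.3 and 4.8.10]{EG}, $\mathcal X_{m,\mathrm{red}}$ cuts out a quotient of dimension $m^2+\kappa m(m-1)/2$ of each lifting ring, and the special fibre of a potentially semi-stable lifting ring is versal to an algebraic substack of $\mathcal X_n$ of finite type over $k$. Let $A$ be the ring of a reduced irreducible component of $\ol P_L$. The resulting formal $A$-point of that algebraic stack is effective, as are the involutions defining the decomposition. They therefore descend to a finitely generated subalgebra $A_0\subset A$. The summands define maps $\Spec A_0\to\mathcal X_m$, which factor through $\mathcal X_{m,\mathrm{red}}$ because $A_0$ is reduced. Summing over the blocks gives $\dim A\le n^2+\kappa(n(n-1)/2-u_L)$.
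\end{proof}

\section{Global deformation rings}\label{global}
\subsection{}
Let $S$ be a finite set of finite places of $F^+$ which split in $F$, containing the set $S_l$ of places above $l$. Let $\rbar:G_{F^+}\to\gn(k)$ be unramified outside $S$, with $\rhobar$ absolutely irreducible and $\rhobar\not\cong\rhobar\otimes\ol\epsilon$. Then neither $\ad\rbar$ nor $\ad\rbar(1)$ has nonzero invariants.

By Clifford theory $\rhobar|_{G_{F(\zeta_l)}}=\oplus_{i\in\Omega}V_i$ with the $V_i$ irreducible and distinct. The action of $G_{F^+}$ on $\ad\rbar$ permutes their projectors up to sign. Thus the abelian group $\Gal(F(\zeta_l)/F^+)$ acts on $\Omega$. The subgroup $\Gal(F(\zeta_l)/F)$ acts transitively, but not faithfully, since $\rhobar$ is not induced from $F(\zeta_l)$. Throughout sections \ref{global} and \ref{unitary} we make two assumptions, which will be arranged in section \ref{lifts}.
\begin{itemize}
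\item[(H1)] For $v\in S$, the group $G_v$ acts trivially on $\Omega$.
\item[(H2)] The elements of $\rhobar(G_{F(\zeta_l)})$ of order prime to $l$ generate $\fl_0=\oplus_i\End(V_i)$ as a Lie algebra over $k$.
\end{itemize}

From now on a \emph{Levi} is a group $L=\prod_j\GL(W_j)$, where the blocks $W_j$ are the sums of the $V_i$ over the parts of a $G_{F^+}$-stable partition of $\Omega$. The blocks are permuted through a simply transitive group. We have $\ad\rbar=\fl\oplus\bigoplus\fu$, where $\fl=\Lie L$ and each $\fu$ is the sum of an orbit of spaces $\Hom(W_i,W_j)$, $i\ne j$. Some element outside $G_F$ fixes all the blocks, so $\fu$ contains $\Hom(W_j,W_i)$ along with $\Hom(W_i,W_j)$.

For a Galois module $\fa$ put $d(\fa)=\sum_{v|\infty}\rank H^0(G_v,\fa)$. Then $d:=d(\ad\rbar)=[F^+:\Q]n(n-1)/2$. A complex conjugation either fixes every block, and exchanges $\Hom(W_i,W_j)$ with $\Hom(W_j,W_i)$, or fixes none. It follows that
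\begin{equation}\label{arch}
d(\fl)\ge d-[F^+:\Q]u_L,
\end{equation}
and that if equality holds then $d(\fu)=\frac12[F^+:\Q]\dim\fu$ for each $\fu$.

Fix a non-principal ultrafilter on the positive integers $N$; limits and statements involving $N$ are taken along it. A \emph{Taylor--Wiles prime of type} $(\gamma,\alpha)$ is a sequence $v=(v_N)$ of places outside $S$, split in $F$, with $q_{v_N}\to1$ in $\Z_l$ and $\rhobar(\Frob_{v_N})=\gamma$, together with an eigenvalue $\alpha$ of $\gamma$. For a lifting $\rho$, let $e_{g,\alpha}$ be the idempotent polynomial in $\rho(g)$ which lifts the projector onto the generalised $\alpha$-eigenspace of $\rhobar(g)$. Put $e_v=e_{\Frob_v,\alpha}$.

Let $Q$ be a finite set of Taylor--Wiles primes whose $N$-th terms form a set $Q_N$ of distinct places. Let $R_{Q_N}$ classify deformations unramified outside $S\cup Q_N$ and framed at each place of $S$, on which inertia at each $v\in Q_N$ acts as $1+(\psi_v-1)e_v$ for a character $\psi_v$ (compare \cite[\S4]{Tho12}). This character factors through the maximal $l$-power quotient $\Delta_v$ of the residual unit group. Put $y_v=\psi_v(\sigma_v)-1$, for a generator $\sigma_v$ of tame inertia. Define
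$$R_Q=\varprojlim_m\ \prod_{\mathrm{ultra}}R_{Q_N}/\mathfrak m^m,\qquad X_Q=\Spec R_Q\longrightarrow X^\loc=\prod_{v\in S}X_v^\square.$$
The embedding dimensions of the $R_{Q_N}$ are bounded, so $R_Q$ is Noetherian. If $Q\subset Q'$, then $X_Q$ is cut out in $X_{Q'}$ by the $y_v$ with $v\in Q'\setminus Q$.

Adding the datum of a lift of the block projectors of $L$, permuted up to sign by $G_{F^+}$, gives in the same way a space $X_{Q,L}$ over $X_L^\loc=\prod X^\square_{v,L}$. It is closed in $X_Q$, because distinct blocks have no common constituent over $F(\zeta_l)$.

We use the presentation theorem of Kisin and Balaji \cite[\S4]{BG}, for the normaliser of $L$ in $\gn$. Since $H^0(G_{F^+},\fl(1))=0$, it presents the global ring framed at $S\cup Q_N$ over the product of the local lifting rings, with $d(\fl)$ more relations than variables. At $v\in Q_N$ our local ring is a power series ring in $n^2$ variables over $\cO[\Delta_v]$. Remove the frames at $Q_N$ and pass to the limit. The relations $(1+y_v)^{|\Delta_v|}-1$ tend to zero, and we obtain
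\begin{equation}\label{pres}
\cO(X_{Q,L})=\cO(X_L^\loc)[[x_1,\dots,x_g]]/(f_1,\dots,f_c),\qquad g-c=|Q|-d(\fl).
\end{equation}

Let $Z_{Q,L}\subset X_{Q,L}$ be the closed set where $(\partial f_i/\partial x_j)$ has rank less than $c$. Equivalently, the relative differentials need more than $|Q|-d(\fl)$ generators there. So $Z_{Q',L}\cap X_Q$ decreases as $Q'\supset Q$ grows. By the Jacobian criterion, $X_{Q,L}\to X^\loc_L$ is flat with geometrically regular fibres away from $Z_{Q,L}$. If $T\subset X_L^\loc$ is closed and irreducible, an irreducible component of its preimage which is not inside $Z_{Q,L}$ thus dominates $T$ and has dimension $\dim T+|Q|-d(\fl)$. Write $Z_Q=Z_{Q,\GL_n}$.

\subsection{}
Let $\Pi$ be the ultrapower of $G_{F^+}$, and $\Pi_0$ the kernel of $(\delta_{F/F^+},\epsilon):\Pi\to\{\pm1\}\times\Z_l^\times$. The group $\rhobar(\Pi_0)$ contains all the elements in (H2). Let $A$ be a complete discrete valuation ring with finite residue field, uniformiser $t$ and fraction field $\cK$. A local homomorphism $x:R_Q\to A$ gives $r_x:\Pi\to\gn(A)$, and each $r_x\bmod t^m$ is an ultraproduct of continuous representations. Call $x$ \emph{large} if for each type $(\gamma,\alpha)$ with $\gamma\in\rhobar(\Pi_0)$ there is $v\in Q$ of that type such that $1+y_v(x)$ has infinite order.

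\begin{lemma}\label{image}
If $x$ is large, there is a Levi $L=L(x)$ such that $x\in X_{Q,L}$ and, in a basis adapted to the blocks, $\rho_x(\Pi_0)$ is Zariski dense in $L$.
\end{lemma}
\begin{proof}
Let $H$ be the Zariski closure over $\ol\cK$. If $1+y_v(x)$ has infinite order, then $H$ contains the torus $\{1+(s-1)e_v\}$, so $e_v\in\Lie H$. By (H2) the Lie algebra $\mathfrak h\subset M_n(A)$ generated by these $e_v$ reduces onto $\fl_0$. Choose $X\in\mathfrak h$ whose reduction has distinct eigenvalues in $k$, and diagonalise it over $A$. Projection to the diagonal is a polynomial in $\ad X$ over $A$, so by Nakayama's lemma $\mathfrak h$ contains all diagonal matrices. The centraliser of the semisimple element $X$ in $H$ therefore has dimension $n$, and $H$ contains the diagonal torus.

The group $H^0$ is reductive, being normalised by an irreducible group. So it is the stabiliser of a decomposition into coordinate subspaces. Their reductions are stable under $\fl_0$, hence are sums of the $V_i$, and they are permuted by $\Pi$. Since $\Pi_0$ fixes each of them, $H=H^0$.
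\end{proof}

Let $x$ be large, and write $\fl,\fu$ also for the summands of $\ad r_x$ given by $L(x)$. We consider two kinds of $\Pi$-module $\fa$.
\begin{itemize}
\item[(i)] $\fa=\fl$, with the action through $r=r_x$.
\item[(ii)] $\cK$ has characteristic zero, and $r=(1+\eta b)r_x$ comes from a point $R_Q\to A[\eta]$, where $b:\Pi\to\fu$ is a cocycle which is not a coboundary over $\cK$. We take $\fa=\fl\oplus\eta\fu\subset\ad r$.
\end{itemize}
In both cases $\fa$ is an algebra containing $\rho(\Pi_0)$, and so contains $e_{g,\alpha}$ for $g\in\Pi_0$.

At level $N$, consider tuples $(\phi,(a_v)_{v\in S})$ with $\phi$ a cocycle in $\fa/t^m$ unramified outside $S\cup Q_N$, such that $\phi|_{G_v}$ is the coboundary of $a_v\in\fa/t^m$ for $v\in S$, and has class in $H^1_{\mathrm{ur}}+H^1(G_v,(A/t^m)e_v)$ for $v\in Q_N$. Let $T_m$ be the ultraproduct of the groups of such tuples, modulo those coming from $\fa/t^m$. Put $T_Q(\fa)=\varprojlim T_m$. Its elements are the first order framed deformations of $r$ in the direction of $\fa$ which are constant at $S$. In particular $T_Q(\fl)$ is the relative tangent module of $X_{Q,L}$ over $X^\loc_L$ at $x$.

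\begin{prop}\label{kill}
There is $Q'\supset Q$ with $\rank T_{Q'}(\fa)\le|Q'|-d(\fa)$.
\end{prop}
\begin{proof}
For $v\in Q$, the module $\fa$ is the sum of the centraliser of $e_v$, which is unramified, and a complement with no $G_v$-cohomology. The Greenberg--Wiles formula therefore gives
$$\length T_m=\length\Sigma_m+m(|Q|-d(\fa)).$$
Here $\Sigma_m$ is the ultraproduct of the groups of classes $\phi$ with values in $\fa^\vee(1)/t^m$, unramified outside $S$, with $\langle\phi(\Frob_v),e_v\rangle=0$ for $v\in Q$. Since $\fa/t$ and $\fa^\vee(1)/t$ have no invariants, $T_Q(\fa)/t^m$ injects into $T_m$, and $\Sigma_m$ is the $t^m$-torsion of $\Sigma=\varinjlim\Sigma_m$. So it suffices to lower the corank of $\Sigma$ whenever it is positive.

A copy of $\cK/A$ in $\Sigma$ gives compatible classes modulo all $t^m$, and hence a cocycle $\phi:\Pi\to\fa^\vee(1)$ which is not a coboundary over $\cK$. Suppose that $\langle\phi(g),e_{g,\alpha}\rangle\ne0$ for some $g=(g_N)\in\Pi_0$ and some $\alpha$. By Chebotarev's theorem choose $v_N$ whose Frobenius agrees with $g_N$ under the $N$-th terms of $r$, $\phi$ and $\epsilon$, to a precision tending to infinity with $N$. Adding this prime to $Q$ lowers the corank. We may therefore assume that
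\begin{equation}\label{van}
\langle\phi(g),e_{g,\alpha}\rangle=0\quad\text{for all }g\in\Pi_0\text{ and all }\alpha,
\end{equation}
and must show that $\phi$ is a coboundary over $\ol\cK$.

First, the $e_{g,\alpha}$ span $\fa\otimes\cK$. In case (i) their span is stable under $L$, so is a Lie ideal. It contains $\mathfrak h$, hence a Cartan subalgebra, and so is everything. In case (ii) the span is a $\Pi$-submodule which surjects onto $\fl\otimes\cK$, and $\fu\otimes\cK$ is irreducible. If the span were proper, the extension would split. Then for $z$ central in $\fl$, the cocycle $[b,z]$ would be a coboundary on the subgroup fixing the blocks. We can take $\ad z$ invertible on $\fu\otimes\cK$, and this subgroup has finite index, so $b$ would be a coboundary.

\emph{Suppose that $\cK$ has characteristic zero.} Comparing \eqref{van} for $g'g$ and $g$ shows that $\phi(g')=0$ for $g'$ in the kernel of $(\ad r,\epsilon)$. The image of $(\ad r,\epsilon)$ is a compact $l$-adic Lie group (it is closed, by a diagonal argument in the ultrapower). Now $\ad r_x\otimes\cK$ is semisimple without invariants, so the Lie algebra of the image of $\ad r$ has no trivial $\Pi$-subquotient. Hence the image of $(\ad r,\epsilon)$ contains an element $(1,s)$ with $s\ne1$. This is central and acts on $\fa^\vee(1)$ by $s$, so $\phi$ is a coboundary.

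\emph{Suppose that $\cK$ has characteristic $l$.} Then $\fa=\fl$, which we identify with its dual by the trace. Let $\tilde H\subset\fl\rtimes L$ be the Zariski closure of the image of $\tilde\rho=(1+\eta\phi)\rho_x$ on $\Pi_0$, and let $N^0$ be the identity component of the reduced kernel of $\tilde H\to L$. Let $\Pi_1=\ker\rhobar\cap\tilde\rho^{-1}(\tilde H^0)$, a normal subgroup of finite index in $\Pi_0$.

Fix $g_0\in\Pi_0$ and $\alpha$. On pairs $(X,\gamma)\in\fl\rtimes L$ where $\gamma$ has distinct eigenvalues, consider the regular function $\prod_e\tr(eX)$, where $e$ runs over the idempotents in $\ol\cK[\gamma]$ which are $L$-conjugate to $e_{g_0,\alpha}$. By \eqref{van} it vanishes, where defined, on $\tilde\rho(g_0\Pi_1)$, and so on its closure $\tilde\rho(g_0)\tilde H^0$. Restricting to a coset of the irreducible group $N^0$, we find one such $e$ orthogonal to $N^0$. As $N^0$ is $L$-stable, it is orthogonal to $e_{g_0,\alpha}$. These idempotents span, so $N^0=0$.

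Thus $\tilde H^0$ is reductive, and its semisimple elements are dense. They are conjugate into $L$, so on each block $W_j$ the group $\tilde H^0$ has traces in $\ol\cK$. The $\ol\cK$-algebra which it spans there meets $\eta\End(W_j)$ in an ideal of trace zero, that is, in $0$. So this algebra is the graph of a derivation, which is inner. After changing $\phi$ by a coboundary, which preserves \eqref{van}, we have $\phi|_{\Pi_1}=0$.

Now $\phi|_{\Pi_0}$ is a homomorphism $(\phi_j)$ to the centre of $\fl$. Multiplying \eqref{van} by $\alpha$ and summing gives $\sum_j\phi_j(g)\tr(\rhobar(g)|W_j)=0$. We may multiply $g$ by any element of the kernel of $\phi|_{\Pi_0}$. The image of this kernel under $\rhobar$ has $l$-power index, so spans $\fl_0$ by (H2). Hence $\phi|_{\Pi_0}=0$. Finally, the abelian group $\Pi/\Pi_0$ acts on the twisted centre of $\fl$ by nontrivial characters, so $\phi$ is a coboundary.
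\end{proof}

\subsection{}
A \emph{local condition} is a product $P=\prod_{v\in S}P_v$, where each $P_v$ is a component or, if $v$ is trivial, possibly $C_*$. It is integral. Write $X_Q^P$, $X^P_{Q,L}$ and $Z^P_{Q,L}$ for its preimages, and put $D=\dim P+|Q|-d$.

\begin{thm}\label{structure}
Given finitely many local conditions, there is a set $Q$ such that each of them has the following properties.
\begin{enumerate}
\item Every irreducible component of $X_Q^P$ has dimension $D$ and characteristic zero.
\item If two of the $P_v$ are Steinberg, then $\dim Z^P_Q\le D-2$ and $X^P_Q$ is irreducible.
\item Every irreducible component of $X_Q^P$ contains a \emph{good point}: a closed point of $X^P_Q[1/l]$ at which $X^P_Q$ is regular, and which is non-degenerate at each $v\in S$ with $P_v\ne C_*$.
\end{enumerate}
\end{thm}
\begin{proof}
\emph{Parts (1) and (2).} Put $\sigma=2$ if two of the $P_v$ are Steinberg, and $\sigma=0$ otherwise. Let $B_Q\subset\ol X_Q$ be the locus where, for some type, all the $y_v$ of that type vanish. If $Q$ has at least $a$ primes of every type, then $\dim B_Q\le\dim X_\emptyset+|Q|-a$. Take $a$ so large that $\dim B_Q\le D-3$. We claim that after enlarging $Q$ we have, for every Levi $L$,
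\begin{equation}\label{zbound}
\dim\ol Z{}^P_{Q,L}\le D-1-\sigma.
\end{equation}
Such bounds persist when $Q$ grows, since each new prime is removed by one equation.

We argue by induction on $L$. For a Levi $L'\subsetneq L$, the inductive hypothesis, Lemma \ref{levi} and \eqref{arch} give
$$\dim\ol X{}^P_{Q,L'}\le\max\bigl(D-1-\sigma,\ \dim\ol P_{L'}+|Q|-d(\fl')\bigr)=D-1-\sigma.$$
Choose $Q'\supset Q$ making the closed set $\ol Z_{Q',L}\cap X_Q$ minimal. It lies in the union of $B_Q$ and these $\ol X_{Q,L'}$. Otherwise it would contain a one-dimensional prime outside this union. Normalising gives a large point $x$ with $L(x)=L$, and Proposition \ref{kill} would remove it. Hence $\dim\ol Z{}^P_{Q',L}\le D-1-\sigma+|Q'\setminus Q|$, which proves the claim.

Taking $L=\GL_n$ gives $\dim\ol X{}^P_Q\le D-1$. By \eqref{pres} every irreducible component of $X_Q^P$ has dimension at least $D$, and (1) follows.

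In (2), the bound on $Z_Q^P$ follows from \eqref{zbound}. Pull back $X_Q^P$ to the normalisation of $P$. The result is cut out by $c$ equations in a complete local domain of dimension $D+c$. By Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA} it stays connected on removing any closed set of dimension less than $D-1$. It is normal away from $Z_Q$, so it is irreducible.

\emph{Part (3): choice of $Q$.} For $x\in X^P_Q[1/l]$ define the non-negative integers
\begin{align*}
s(x)&=\dim\Omega_{X_Q/X^\loc}\otimes k(x)-(|Q|-d),\\
h(x)&=\dim\Omega_{X^P_Q/\cO}\otimes k(x)-(D-1).
\end{align*}
Neither increases under generisation of $x$ or enlargement of $Q$. For an irreducible component $W$ of $X^P_Q$, let $w(W)$ be the generic value of $s+h$. Let $\ell(W)$ be the generic length of $X_Q^P$ along $W$, and $e(W)$ the Hilbert--Samuel multiplicity of $W$.

Suppose $Q'=Q\cup\{v\}$. For a component $W'$ of $X^P_{Q'}$, let $i(W',W)$ be the order of vanishing of $y_v|_{W'}$ along $W$. By (1) and the standard inequalities for multiplicities,
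$$e(W')\le\sum_Wi(W',W)e(W),\qquad\sum_{W'}\ell(W')i(W',W)\le\ell(W).$$
So $\sum_P\sum_Ww(W)\ell(W)e(W)$ does not increase with $Q$, and stays constant only if $w(W')=w(W)$ whenever $W\subset W'$. Enlarge $Q$ so that this sum is minimal. Then for any $Q'\supset Q$ and components $W\subset W'$, the generic values of $s$ and of $h$ on $W$ and on $W'$ agree.

\emph{The diagonal part.} Fix $W$. Since $\ol W\not\subset B_Q$, there is for each type a prime $v$ such that $1+y_v$ is not a root of unity on $W$. By Baire's theorem, countably many proper closed subsets do not cover the closed points of $W[1/l]$. So we can choose a large closed point $x$ at which $s$ and $h$ take their generic values, and which lies in no $X_{Q,L'}$ not containing $W$. Then $L=L(x)$ is the smallest Levi with $W\subset X_{Q,L}$. By the choice of $Q$, neither $s(x)$ nor $h(x)$ changes when $Q$ is enlarged.

The relative tangent space at $x$ is the sum of $T_Q(\fl)\otimes\cK$ and of terms indexed by the $\fu$, and the latter are unchanged by new primes. Since $s(x)$ cannot drop, Proposition \ref{kill} shows that $x\notin Z_{Q,L}$. So $W$ dominates an irreducible component of $P_L$, of dimension $\dim P-d+d(\fl)$. This forces equality in \eqref{arch} and, at every place, in Lemma \ref{levi}. When $P_v\ne C_*$, the image of $W$ in $X^\square_{v,L}$ therefore has the dimension of a product of components for the blocks (up to conjugation), and so is dense in one. A general point of such a product is non-degenerate, as the blocks can be twisted independently. We may thus choose $x$ so that its image $y\in P_L$ is non-degenerate at these places and is a regular point of $(P_L)_{\mathrm{red}}$.

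Now $P$ is regular at $y$. Its tangent space decomposes as $\mathcal Z(\fl)\oplus\bigoplus\mathcal Z(\fu)$, and that of $X^P_Q$ at $x$ as $T^P(\fl)\oplus\bigoplus T^P(\fu)$. Each $v\nmid l$ contributes $\dim\fu$ to $\mathcal Z(\fu)$. Each $v|l$ contributes $(1+\frac12[F^+_v:\Q_l])\dim\fu$, because the Hodge--Tate weights of $\fu$ are nonzero and symmetric about zero. So
$$\dim\mathcal Z(\fu)=|S|\dim\fu+d(\fu).$$
Write $\dim T^P(\fu)=|S|\dim\fu+h_\fu$; the first term accounts for the vectors whose cocycle is a coboundary. We have $\dim T^P(\fl)\le\dim\mathcal Z(\fl)+|Q|-d(\fl)$. Hence if all $h_\fu$ vanish, the tangent space at $x$ has dimension at most $D-1$, and $x$ is good.

\emph{The off-diagonal part.} Suppose $h_\fu>0$, and choose an integral vector $b\in T^P(\fu)$ whose cocycle is not a coboundary. Form $\fa=\fl\oplus\eta\fu$, and take $Q'$ as in Proposition \ref{kill}. Since $x\notin Z_{Q',L}$, the reduced scheme of $X^P_{Q',L}$ is regular at $x$, and coincides there with a component $W'\supset W$ of $X^P_{Q'}$. It contains the fibre $\mathcal F$ of $X_{Q',L}$ over $y$, which is regular of dimension $|Q'|-d(\fl)$ at $x$.

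As $h(x)$ is the generic value of $h$ on $W'$, the differentials of $X^P_{Q'}$ restrict to a free module on $\mathcal F$ near $x$. So for each tangent vector $\xi:\Spec\cK[\eta']\to\mathcal F$, the vector $b$ extends to a tangent vector $b'$ of $X^P_{Q'}$ along $\xi$. By projection we may take $b'$ in the $\fu$-part, and then the choices form a torsor under $T^P(\fu)$. The pairs $(\xi,b')$ are distinct framed deformations of $(1+\eta b)r_x$ in the direction of $\fa$, and they vary at $S$ only by an element of $\eta\eta'\mathcal Z(\fu)$. Those for which this element vanishes lie in $T_{Q'}(\fa)\otimes\cK$. Therefore
$$\rank T_{Q'}(\fa)\ge|Q'|-d(\fl)+\dim T^P(\fu)-\dim\mathcal Z(\fu)=|Q'|-d(\fa)+h_\fu,$$
contradicting the choice of $Q'$.
\end{proof}

\section{Automorphic forms on unitary groups}\label{unitary}
\subsection{}
Keep the assumptions of section \ref{global}. Suppose also that $F/F^+$ is unramified at all finite places, and that $S=S_l\sqcup Y\sqcup\{v_1\}$, where the places of $Y$ are trivial and $q_{v_1}\not\equiv1\pmod l$. Suppose that $\rbar=\rbar_\pi$, with $\pi$ unramified outside $S$ and having Iwahori-fixed vectors at $S$.

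Consider all local conditions in which $P_v$ is a semi-stable component with the weights of $\pi$ for $v\in S_l$, a unipotently ramified component for $v=v_1$, and one of $C_\lambda,C_\chi,C_*$ for $v\in Y$. Choose $Q$ for these by Theorem \ref{structure}, and omit it from the notation. Let $X^1\subset X$ be the preimage of the reduced union of those conditions which use only the $C_\lambda$ at $Y$. For $w\in Y$ define $X^w$ in the same way, but with $C_\chi$ at $w$. These spaces are equidimensional of dimension $1+n^2|S|+|Q|$.

For $v\in Y\cup\{v_1\}$ let $\cH_v$ be the Hecke algebra of the Iwahori subgroup $\mathrm{Iw}$. It is generated by $T_1,\dots,T_{n-1}$ and the commuting Bernstein elements $\theta_j^{\pm1}$, normalised by
$$\theta_1\cdots\theta_j=q_v^{j(j-1)/2}[\mathrm{Iw}\,\diag(\varpi_v1_j,1_{n-j})\,\mathrm{Iw}].$$
Let $\varepsilon_v\in\cH_v[1/l]$ be the idempotent of the sign character $T_j\mapsto-1$ of the finite Hecke algebra. The irreducible generic module with monodromy of type $\lambda$ is induced from Steinberg characters on pairwise unlinked segments. It has dimension $n_\lambda$, its $\theta$-weights are the shuffles of the segments, and $\varepsilon_v$ has rank one on it. It is the only irreducible module with its central character on which $\varepsilon_v\ne0$.

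\begin{prop}\label{patch}
There are a power series ring $S_\infty\to R_Q$ in $n^2|S|+|Q|$ variables over $\cO$, with augmentation ideal $\fn$, and coherent modules $\cM$ on $X^1$ and $\cM^w$ on $X^w$, finite free over $S_\infty$, with the following properties.
\begin{enumerate}
\item $R_Q/\fn$ is the universal ring for deformations unramified outside $S$, and $\cM/\varpi\cong\cM^w/\varpi$ over $R_Q$.
\item Each $\cH_v$ acts $R_Q$-linearly on $\cM$, and $\prod_j(T-\theta_j)$ acts as the characteristic polynomial of $\Frob_v$. Moreover
$$(\cM/\fn)[1/l]\cong\bigoplus_{\pi'}\ \bigotimes_{v\in Y\cup\{v_1\}}(\pi'_v)^{\mathrm{Iw}},$$
where $\pi'$ runs over a set of distinct RACSDC lifts of $\rhobar$ which includes $\pi$. The same holds for $\cM^w$, with $w$ omitted and a different set of $\pi'$.
\item $\cM[1/l]$ has a perfect $S_\infty[1/l]$-bilinear pairing for which $R_Q$ and all the $T_j$ and $\theta_j$ are self-adjoint.
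\end{enumerate}
\end{prop}
\begin{proof}
Let $G$ be the unitary group of $\sum x_i\ol x_i$ over $\cO_{F^+}$. It is compact at infinity and reductive at all finite places. Its automorphism $g\mapsto\ol g$ is the transpose inverse at split places. Let $U_v=\mathrm{Iw}$ at $Y\cup\{v_1\}$ and $U_v=G(\cO_{F^+_v})$ elsewhere. Because of $v_1$, the finite groups $G(F^+)\cap gUg^{-1}$ have order prime to $l$. Let $\Lambda$ be a lattice in the tensor product of the algebraic representation given by the weight of $\pi$ with the Steinberg representations of the residual groups at $S_l$. Such a Steinberg representation occurs in a generic representation exactly once if there are Iwahori-fixed vectors, and not at all otherwise.

For $v\in Q_N$, with $\alpha$ of multiplicity $a$, shrink $U_v$ to the kernel of the map from the parahoric of type $(a,n-a)$ to $\Delta_v$ given by the determinant of the first block. Let $M_N$ be the space of $\Lambda$-valued automorphic forms of this level, localised at $\rhobar$ and at the eigenvalues $\binom aj\alpha^j$ of the operators $[U_v\diag(\varpi_v1_j,1_{n-j})U_v]$, $1\le j\le a$. Define $M^w_N$ by twisting $\Lambda$ by the character of $U_w$ which selects the type $\oplus\chi_i$. By \cite[Th\'eor\`emes 5.4 and 5.9]{Lab}, after inverting $l$ these are sums over RACSDC lifts $\pi'$ of $\rhobar$, each occurring with multiplicity one.

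The local factor at $v\in Q_N$ is computed by the Jacquet module, as in \cite[\S5]{Tho12}. Since $q_v\equiv1\pmod l$, the parts of the cuspidal support with Frobenius eigenvalues congruent and not congruent to $\alpha$ are unlinked. So $\pi'_v=\pi_1\times\pi_2$ accordingly, with $\pi_1,\pi_2$ generic, and localisation selects the invariants of $\pi_1\otimes\pi_2$. These are one-dimensional if $\pi_2$ is unramified and $\pi_1$ is unramified up to a twist given by a character of $\Delta_v$, and zero otherwise.

Hence, by \cite[Proposition 3.4.4]{CHT}, the unframed version of $R_{Q_N}$ acts on $M_N$ through the spherical Hecke algebra, and the $\psi_v$ give the diamond operators. The module $M_N$ is free over $\cO[\prod\Delta_v]$, and its coinvariants form a Hecke-stable lattice in the space displayed in (2). Such lattices fall into finitely many isomorphism classes. Let the variables of $S_\infty$ be the $y_v$ and the framing variables. Extend $M_N$ to $R_{Q_N}$, take ultraproducts modulo powers of the maximal ideal of $S_\infty$, and pass to the limit. This gives $\cM$, and similarly $\cM^w$. Properties (1) and (2), and the statements on supports, hold at each finite level by local-global compatibility, and so in the limit.

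For (3), choose a non-degenerate form on $\Lambda$ with $(u\mu,\ol u\mu')=(\mu,\mu')$. Let $z$ be the adelic element equal to the long Weyl element $w_0$ at $Y\cup\{v_1\}$, to $\diag(\varpi_v1_a,1_{n-a})$ at $Q_N$, and to $1$ elsewhere. Then $z^{-1}\ol Uz=U$, and we put
$$\langle f,f'\rangle=\sum_{g\in G(F^+)\backslash G(\A^\infty_{F^+})/U}\frac{(f(g),f'(\ol gz))}{|G(F^+)\cap gUg^{-1}|}.$$
The cokernel of the resulting map to the dual is killed by a power of $l$ depending only on $\Lambda$. The adjoint of $[UhU]$ is $[Uz^{-1}\,{}^th\,zU]$. So the spherical operators, the diamond operators and the operators at $Q_N$ are self-adjoint. The pairing thus restricts to $M_N$, is equivalent to a bilinear pairing with values in $\cO[\prod\Delta_v]$, and patches to a pairing which is perfect after inverting $l$. At $v\in Y\cup\{v_1\}$, the adjoint of a generator $h=T_j$ or $\theta_1\cdots\theta_j$ is $T_{w_0}^{-1}hT_{w_0}$. Applying $T_{w_0}^{-1}$ to the second variable at each such place gives (3).
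\end{proof}

\begin{lemma}\label{mult}
The support of $\cM$ is a union of irreducible components of $X^1$. Let $W$ be one of them, lying over local components with generic monodromy $\lambda_v$. For $I\subset Y\cup\{v_1\}$, the generic length of $(\prod_{v\notin I}\varepsilon_v)\cM[1/l]$ along $W$ is $\prod_{v\in I}n_{\lambda_v}$. The same holds for $\cM^w$, with $w$ omitted.
\end{lemma}
\begin{proof}
The first claim holds because $\cM$ has depth $\dim X^1$. The map $W\to\Spec S_\infty$ is finite and surjective, so $W$ contains the point $x$ of some $\pi'$. The completion $\cM_x^\wedge$ is free over the completion $\hat S$ of $S_\infty$ at $\fn$. Its fibre is an irreducible $\otimes\cH_v$-module, on which $\varepsilon=\prod\varepsilon_v$ has rank one. So $\varepsilon\cM_x^\wedge$ is free of rank one over $\hat S$, and by Nakayama's lemma it generates $\cM^\wedge_x$ under the Hecke algebras. Thus $R_Q$ acts on $\cM_x^\wedge$ through a homomorphism to $\hat S$, and generic lengths equal dimensions of fibres at $x$. Finally $\pi'_v$ has monodromy $\lambda_v$, since it is non-degenerate.
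\end{proof}

\subsection{}
Let $P$ be one of our local conditions, with $P_v=C_*$ for $v$ in a subset $Y'\subset Y$ and $P_v=C_{\lambda_v}$ on the rest of $Y$. Let $x$ be a good point of $X^P$. At $x$, the $f_i$ of \eqref{pres} are part of a regular system of parameters of the power series ring over $P$. By Lemma \ref{unip}(1), the completed local ring of $X^1$ at $x$ is therefore
$$R=E'[[(t_i,b_i)_{i\in I},z_1,z_2,\dots]]/(t_ib_i)_{i\in I},\qquad I=Y'\times\{1,\dots,n-1\}.$$
Its branches are the regular rings $R_J=R/(t_i\ (i\in J),\ b_i\ (i\notin J))$, for $J\subset I$. Let $\cJ$ be the set of $J$ whose branch lies in the support of $\cM$.

\begin{prop}\label{cube}
If $\cJ$ is non-empty, then $\cJ=\{J:J\supset J_0\}$ for some $J_0\subset I$.
\end{prop}
\begin{proof}
Complete $\cM$ at $x$ and apply $\varepsilon_v$ for all $v\notin Y'$. The result $\cM'$ is maximal Cohen--Macaulay over the Gorenstein ring $R$. By Proposition \ref{patch}(3) and uniqueness of the canonical module, it has a perfect $R$-valued pairing for which the $T_j$ and $\theta_j$ at $Y'$ are self-adjoint. At $v\in Y'$ the Frobenius eigenvalues $X_1,\dots,X_n\in R$ are residually distinct. So $\cM'$ is the orthogonal sum of weight spaces, on each of which $(\theta_j)$ acts by a permutation of $(X_j)$.

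Let $N$ be the weight space where $\theta_j=X_j$ for all $j$ and all $v\in Y'$. For $i=(v,j)$ let $N_i$ be the one obtained by exchanging $X_j$ and $X_{j+1}$ at $v$. By Lemma \ref{mult}, the generic fibre of $\cM'$ on a branch $J\in\cJ$ contains the irreducible generic module as a constituent and has the same dimension, so equals it. Hence on this branch $N$ has rank one, while $N_i$ has rank one if $i\notin J$ and rank zero if $i\in J$.

The operator $\tau=T_j\theta_j-\theta_jT_j$ is skew-adjoint. By the Bernstein relations it maps $N$ to $N_i$, and $\tau^2=(q_v\theta_j-\theta_{j+1})(q_v\theta_{j+1}-\theta_j)$. So for $u\in N$
\begin{equation}\label{tau}
\langle\tau u,\tau u\rangle=(\text{unit})\cdot t_i\langle u,u\rangle.
\end{equation}

For $J\in\cJ$, let $\Delta_J$ be the discriminant of $N$ on that branch, an element of $\mathrm{Frac}(R_J)^\times$ modulo squares. By perfectness its valuation is even at any height one prime lying on no other branch. The remaining height one primes $\fp$ are the generic points of the intersections of two branches $J$ and $J\cup\{i\}$, and $R_\fp$ is then a node. If $R'$ is one branch of this node, $\Hom(R',R_\fp)$ is the maximal ideal of $R'$. Consequently \emph{a self-dual torsion-free $R_\fp$-module of rank one on one branch and rank zero on the other has discriminant of odd valuation.}

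Let $J\in\cJ$ and $i\notin J$, and put $J'=J\cup\{i\}$. The italicised statement applies to $N_i$, so by \eqref{tau} the valuation of $\Delta_J$ at $t_i$ is even. The statement therefore cannot apply to $N$, and so $J'\in\cJ$. Thus $\cJ$ is closed under enlarging sets. Moreover $N_\fp$ has rank one on both branches, so is either free or the direct sum of the two branches. In the second case the sum would be orthogonal, and $\Delta_J$ would again have odd valuation. So $N_\fp$ is free. It follows that $\Delta_J$ and $\Delta_{J'}$ both have even valuation at $\fp$, and have the same residue modulo squares.

Since $R_J$ is factorial, these computations show that for every $J\in\cJ$
$$\Delta_J=(\text{unit})\cdot\prod_{i\in J_0(J)}b_i,\qquad\text{where }J_0(J)=\{i\in J:J\setminus\{i\}\notin\cJ\}.$$
The $b_i$ with $i\in J$ are distinct prime elements on the intersection of the branches $J$ and $J'$. Comparing residues there gives $J_0(J)=J_0(J')$. So $J_0=J_0(J)$ is independent of $J\in\cJ$. Every member of $\cJ$ contains $J_0$, and stays in $\cJ$ when an element outside $J_0$ is deleted. This proves the proposition.
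\end{proof}

\subsection{}
Let $P$ be one of our local conditions, not involving $C_*$, with two Steinberg factors and at most one factor $C_\chi$. Then $X^P$ is irreducible. Put $m(P)=1$ if it lies in the support of the relevant module $\cM$ or $\cM^w$, and $m(P)=0$ otherwise.

\begin{prop}\label{steinberg}
Among such $P$ not involving $C_\chi$, the value $m(P)$ depends only on the factors at $S_l\cup\{v_1\}$.
\end{prop}
\begin{proof}
It is enough to fix two Steinberg places and change the factor at a third place $w\in Y$, since such steps make every factor at $Y$ Steinberg. Write $P=P'\times C_\lambda$, where $P'$ runs over the products away from $w$ which are Steinberg at the two fixed places. Proposition \ref{cube}, at a good point of $X^{P'\times C_*}$, gives
\begin{equation}\label{mono}
m(P'\times C_{(1,\dots,1)})\le m(P'\times C_\lambda).
\end{equation}

Let $\mathfrak q$ be a generic point of some $\ol{P'}$. For any $P'$ let $a(P')$ be the length of $\ol{P'}$ at $\mathfrak q$, multiplied by the product of the $n_{\lambda_v}$ over its factors away from $l$. Let $\fp$ be a generic point of the preimage in $X$ of the product of the closure of $\mathfrak q$ with $\ol C_\lambda$. It has dimension at least $D-1$, so $\fp\notin Z$ by Theorem \ref{structure}(2). Hence $\fp$ lies over the generic point of that product, and lengths at $\fp$ can be computed on $X^\loc$.

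By Lemma \ref{unip}(2), the irreducible components of $X^1$ through $\fp$ are the $X^{P'\times C_\lambda}$ with $a(P')>0$; those of $X^w$ are the $X^{P'\times C_\chi}$ with $a(P')>0$. The cycle of a flat module modulo $\varpi$ is the reduction of its cycle. So if we compare the lengths of $\cM/\varpi\cong\cM^w/\varpi$ at $\fp$, Lemmas \ref{mult} and \ref{unip}(3) give
$$\sum_{P'}a(P')\,m(P'\times C_\lambda)=\sum_{P'}a(P')\,m(P'\times C_\chi).$$
The right side does not depend on $\lambda$. Hence \eqref{mono} is an equality whenever $a(P')>0$, and every $P'$ has $a(P')>0$ for some $\mathfrak q$.
\end{proof}

For a collection $\mathcal C=(C_v)_{v\in S}$ of components, let $R^{\mathcal C}$ classify the deformations of $\rbar$ which are unramified outside $S$ and lie on $C_v$ for $v\in S$. Call $\mathcal C$ \emph{automorphic} if $R^{\mathcal C}$ is finite over $\cO$ and all its $\ol\Q_l$-points come from RACSDC representations.

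\begin{thm}\label{core}
Let $C_v$ be the component containing $\rho_\pi|_{G_v}$ for $v\in S_l\cup\{v_1\}$, and any $C_{\lambda_v}$ for $v\in Y$. Suppose that $Y$ contains disjoint two-element sets $Y_1,Y_2$ at which $\pi$ and $\mathcal C$ are unramified. Then $\mathcal C$ is automorphic.
\end{thm}
\begin{proof}
Let $m$ be the value given by Proposition \ref{steinberg} for these factors at $S_l\cup\{v_1\}$. Let $W$ be any irreducible component of $X^{\mathcal C}$. Let $P$ be obtained from $\mathcal C$ by putting $C_*$ at $Y'=Y_1\cup Y_2$. Then $X^P$ is cut out in $X^{\mathcal C}$ by $4n$ equations and has codimension $4n$. So $W$ contains an irreducible component of $X^P$, and hence a good point.

At this point $W$ is the branch $J=\emptyset$. The branches $I$ and $I_j=Y_j\times\{1,\dots,n-1\}$, $j=1,2$, each have two Steinberg factors. So they belong to $\cJ$ if and only if $m=1$. Now apply Proposition \ref{cube}. If $\emptyset\in\cJ$, then $I\in\cJ$ and $m=1$. Conversely, if $m=1$ then $J_0\subset I_1\cap I_2=\emptyset$. Thus $W$ lies in the support of $\cM$ if and only if $m=1$.

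Applying this to the components of $\pi$ itself, and to a component of the support through $\pi$, gives $m=1$. So for any $\mathcal C$ as in the statement, $X^{\mathcal C}$ lies in the support of $\cM$. Therefore $\Spec R^{\mathcal C}$ lies in the support of the finite $\cO$-module $\cM/\fn$, and the theorem follows from Proposition \ref{patch}(2).
\end{proof}

\section{Lifts of prescribed types}\label{lifts}
\subsection{}
We now drop the assumptions of the last two sections. Let $F$ be any imaginary CM field, let $n\ge2$ be prime to $l$, and let $\rbar=\rbar_\pi$, with $\rhobar$ irreducible and $\rhobar\not\cong\rhobar\otimes\ol\epsilon$. Let $S$ be a finite set of finite places of $F^+$ containing $S_l$ and the places where $\rbar$ ramifies. At non-split places, components are defined as in section \ref{local} but with $\gn$-valued liftings \cite[\S3]{BG}. The ring $R^{\mathcal C}$ is unchanged if we enlarge $S$ by adding unramified components.

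Since $\rbar$ is odd, $H^0(G_{F^+},\ad\rbar(1))=0$ and the weights are regular, \cite[Theorem B and \S4]{BG} gives $\dim R^{\mathcal C}\ge1$. So if $\mathcal C$ is automorphic, $R^{\mathcal C}$ has a $\ol\Q_l$-point, and there is an automorphic lift on $\mathcal C$.

All extensions of $F$ below are CM and linearly disjoint from $\ol F{}^{\ker\rhobar}(\zeta_l)$, so they preserve our hypotheses. Soluble ones exist with prescribed behaviour at finitely many places \cite[Lemma 4.1.2]{CHT}.

\begin{lemma}\label{descent}
Let $F'/F$ be soluble, and let $M/F'$ be cyclic of degree $m\ge1$. Let $\theta:G_M\to\cO^\times$ be an algebraic character with $\theta\theta^c=\epsilon^{n-nm}$, such that $\rhobar\otimes\Ind_M^{F'}\ol\theta$ is irreducible and automorphic. Let $\mathcal D$ be a collection of components for this representation, at places split in $F'$. Suppose that $\rho\mapsto\rho\otimes\Ind\theta$ carries $\mathcal C$ into $\mathcal D$ at every finite place. If $\mathcal D$ is automorphic, so is $\mathcal C$.
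\end{lemma}
\begin{proof}
The tensor product of the universal deformation with $\Ind\theta$ is conjugate self-dual up to $\epsilon^{1-nm}$, with sign determined by its reduction. So it gives a map $R^{\mathcal D}\to R^{\mathcal C}$. Let $A$ be a quotient of $R^{\mathcal C}/\varpi$ which is a domain. Then $R^{\mathcal D}\to A$ factors through $k$, so the representation over $A$ has finite image, and its traces lie in $k$. Traces generate $R^{\mathcal C}$ by \cite[Lemma 2.1.12]{CHT}, so $A=k$. Hence $R^{\mathcal C}$ is finite over $\cO$. Automorphy of an irreducible representation descends through induction, twisting and soluble base change \cite[Lemmas 2.2.1, 2.2.2 and 2.2.4]{BLGGT}.
\end{proof}

\begin{lemma}\label{tensor}
Let $M/F$ be cyclic of degree $n$, and let $\ol\theta:G_M\to k^\times$ be a character. Let $u\nmid l$ be a place of $F$, split in $M$ and unramified in $\rhobar$. Suppose that $\ol\theta$ is ramified of order two at one place above $u$ and unramified at the others. Then $\rhobar'=\rhobar\otimes\Ind\ol\theta$ is irreducible, is not isomorphic to $\rhobar'\otimes\ol\epsilon$, and satisfies \emph{(H2)}.
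\end{lemma}
\begin{proof}
The elements of $\rhobar(G_{F(\zeta_l)})$ of order prime to $l$ generate a normal subgroup of $l$-power index. The $V_i$ stay irreducible on it, because $l\nmid\dim V_i$. They stay distinct, because an $l$-group has nonzero invariants on any nonzero $k$-representation. So these elements generate $\fl_0$ as an associative algebra.

Let $\mathfrak w$ be the Lie algebra generated by the elements of $\rhobar'(G_{F(\zeta_l)})$ of order prime to $l$. Write $E_{ab}$ for the matrix units of $\Ind\ol\theta$, whose image has order prime to $l$. Inertia above $u$ gives the elements $1\otimes(1-2E_{bb})$. Multiplying by these and using linear disjointness, we find $\gamma\otimes E_{ab}\in\mathfrak w$ for all $a,b$ and all $\gamma\in\rhobar(G_{F(\zeta_l)})$ of order prime to $l$. For $a\ne b$ we have $[\gamma\otimes E_{aa},X\otimes E_{ab}]=\gamma X\otimes E_{ab}$. So $\mathfrak w$ contains $\fl_0\otimes E_{ab}$, and hence $\oplus_i\mathfrak{sl}(V_i\otimes k^n)$.

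The characters of the $V_i$ are linearly independent, and are determined by their values on elements of order prime to $l$. So the block traces map $\mathfrak w$ onto $k^\Omega$, and $\mathfrak w=\oplus_i\End(V_i\otimes k^n)$. This is (H2). The other claims follow, since $\Gal(F(\zeta_l)/F)$ permutes these constituents transitively but not faithfully.
\end{proof}

Recall from \cite[\S1.4]{BLGGT} that a potentially crystalline lifting is \emph{potentially diagonalizable} if, over some finite extension, it lies on the same crystalline component as a sum of characters. This depends only on its potentially crystalline component. We now state the main theorem with all of its hypotheses.

\begin{thm}\label{main}
Let $F$ be an imaginary CM field, let $n\ge2$, and let $l\nmid n$ be prime. Let $\pi$ be an RACSDC automorphic representation of $\GL_n(\A_F)$. Suppose that $\rhobar=\rhobar_\pi$ is irreducible and that $\rhobar\not\cong\rhobar\otimes\ol\epsilon$.

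Let $S$ be a finite set of finite places of $F^+$, containing those above $l$ and those where $\rbar$ ramifies. For each $v\in S$ choose a component $C_v$ for $\rbar|_{G_v}$. For each $v|l$ assume one of the following.
\begin{itemize}
\item[(a)] Over some finite extension of $F_v^+$, the representation $r_\pi$ and all points of $C_v$ lie on one component. (For example, $C_v$ contains $r_\pi|_{G_v}$.)
\item[(b)] Both $r_\pi|_{G_v}$ and $C_v$ are potentially diagonalizable.
\end{itemize}
Then there is an RACSDC automorphic representation $\pi'$ of $\GL_n(\A_F)$ such that
\begin{enumerate}
\item $r_{\pi'}$ lifts $\rbar$;
\item $r_{\pi'}|_{G_v}$ lies on $C_v$, and so has the type of $C_v$, for every $v\in S$;
\item $\pi'$ is unramified outside $S$.
\end{enumerate}
Moreover $R^{\mathcal C}$ is finite over $\cO$, and all its $\ol\Q_l$-points are automorphic.
\end{thm}
\begin{proof}
We must show that $\mathcal C$ is automorphic. By Lemma \ref{descent} with $m=1$ we may make a soluble base change. So we may assume that the places of $S$ split in $F$, and that $\rhobar$ and $\ol\epsilon$ are trivial at each $v|l$. In case (a) we may assume that $C_v$ contains $\rho_\pi|_{G_v}$. In case (b) we may assume that $\rho_\pi|_{G_v}$ lies on the crystalline component of a sum of characters $\oplus\psi_i$, and that $C_v$ is the crystalline component of $\oplus\psi'_i$.

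Suppose first that $\oplus_{i,j}\psi_i\psi'_j$ has regular weights at each place of kind (b). Choose a cyclic extension $M/F$ of degree $n$, coming from a totally real extension of $F^+$ split above $l$. Choose a place $u$ of $F$ lying over a place outside $S$ which splits completely in $M$. By \cite[Lemma A.2.5]{BLGGT} there are algebraic characters $\theta,\theta'$ of $G_M$ with $\theta\theta^c=\theta'(\theta')^c=\epsilon^{n-n^2}$ and with the following restrictions to inertia.
\begin{itemize}
\item Above $u$, $\theta$ is as in Lemma \ref{tensor}.
\item At the $i$-th place of $M$ above a place of kind (a), both are $\epsilon^{iN}$, for a large integer $N$.
\item At the $i$-th place above a place of kind (b), $\theta$ is $\psi'_i$ and $\theta'$ is $\psi_i$.
\end{itemize}
Multiplying $\theta'$ by the Teichm\"uller lift of $\ol\theta/\ol\theta{}'$, we may assume that $\ol\theta=\ol\theta{}'$.

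The representation $\rho_\pi\otimes\Ind\theta$ has regular weights, and its reduction is irreducible by Lemma \ref{tensor}. By base change and automorphic induction \cite{AC} it comes from an RACSDC representation $\pi_1$. Over a large enough extension of $F_v^+$, for $v|l$, the family $C_v\otimes\Ind\theta'$ lies on the unique semi-stable component through $\rho_{\pi_1}$. In case (b), both lie on the component of $\oplus\psi_i\psi'_j$. In case (a), the characters in $\Ind\theta$ and $\Ind\theta'$ differ by unramified twists which are residually trivial, so both lie in one irreducible semi-stable family.

Now choose a soluble extension $F'/F$ which realises these local extensions and is unramified over its maximal totally real subfield at all finite places. We also ask that the places above $S$, and above the ramification of $\pi,M,\theta,\theta'$, be split, with $\rhobar\otimes\Ind\ol\theta$ trivial there. Those not above $l$ should be trivial places, at which $\rho_{\pi_1}$ and $C_v\otimes\Ind\theta'$ are unipotently ramified. Let $Y$ consist of these and of four further trivial places, at which everything is unramified. Choose a further split place $v_1$ whose Frobenius is a nontrivial element of $\Gal(F'(\zeta_l)/F')$ acting trivially on $\Omega$. Then (H1) holds, and (H2) holds by Lemma \ref{tensor}. Theorem \ref{core} applies to the base change of $\pi_1$ and to components containing the $C_v\otimes\Ind\theta'$. By Lemma \ref{descent}, $\mathcal C$ is automorphic.

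In general, define $\mathcal C''$ by replacing $C_v$, at each place of kind (b), by the crystalline component of $\oplus_i\epsilon^{iN}$ for a large $N$. The case just proved applies to $\pi$ and $\mathcal C''$, and gives an automorphic lift $\pi''$ on $\mathcal C''$. It then applies to $\pi''$ and $\mathcal C$.
\end{proof}

Every characteristic zero lifting at a place $v\nmid l$ lies on a component. So, taking the components of $\pi$ above $l$, we obtain the conclusion of \cite[Theorem 5.1.5]{Gee} in any weight, for any ramification of $l$ in $F$, and at non-split places too.

\begin{rem}\label{sharp}
The condition $\rhobar\not\cong\rhobar\otimes\ol\epsilon$ cannot be omitted. It fails when $\zeta_l\in F$, and then so does the theorem, for every $\pi$ with $l\nmid 2n$. Indeed, choose a split place $v\nmid l$ and a character $\psi$ of $G_v$ of $l$-power order with $\psi(\zeta_l)\ne1$ under local reciprocity. Take the components of $r_\pi$, twisted by $\psi$ at $v$. For a lift $\rho'$ on these components, $\det\rho'/\det\rho_\pi$ would be unramified outside $v$ and would take the value $\psi(\zeta_l)^{2n}\ne1$ on the principal idele $\zeta_l$.
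\end{rem}

\subsection{}
The corresponding statement over totally real fields follows.

\begin{corollary}\label{real}
Let $F^+$ be totally real, and let $\pi$ be a regular algebraic, essentially self-dual, cuspidal representation of $\GL_n(\A_{F^+})$, with $n$ even and $l\nmid n$. Suppose that $\rho_\pi$ is valued in $\GSp_n$ with totally odd similitude character $\nu$, that $\rhobar_\pi$ is irreducible, and that $\rhobar_\pi\not\cong\rhobar_\pi\otimes\ol\epsilon$. Then the conclusions of Theorem \ref{main} hold for $\GSp_n$-valued liftings of similitude $\nu$, with $\pi'$ of the same kind as $\pi$.
\end{corollary}
\begin{proof}
The module $\mathfrak{sp}_n$ is a self-dual direct summand of $\ad\rhobar_\pi$. So \cite[Theorem B]{BG} again gives $\dim R^{\mathcal C}\ge1$, and $R^{\mathcal C}$ is generated by traces. Choose a soluble CM extension $F$ of $F^+$, linearly disjoint from the field cut out by $\rhobar_\pi$ and $\ol\epsilon$, in which the places above $S$ are split and the extensions in (a) are realised. Over $F$, twist by an algebraic character $\psi$ with $\psi\psi^c=\epsilon^{1-n}\nu^{-1}$. Now apply Theorem \ref{main}, and descend as in Lemma \ref{descent}.
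\end{proof}

For $n=2$ this contains \cite[Corollary 3.1.7]{Gee}, because potentially Barsotti--Tate representations are potentially diagonalizable \cite[Lemma 4.4.1]{GK}. The condition on the twist is needed here as well, by Serre's example with $l=3$ and $\rhobar$ induced from $\Q(\sqrt{-3})$ (see the introduction to \cite{EGPZ}).

\end{document}
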